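\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Co}{\mathscr{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\Dw}{\mathbf{D}^b_\omega}
\newcommand{\pD}{{}^p\mathbf{D}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rh}{R\mathcal{H}\mathit{om}}
\newcommand{\ep}{\varepsilon}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
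\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{es}[teo]{Example}
\newtheorem{oss}[teo]{Remark}
\newtheorem{df}[teo]{Definition}

\title{\sc Perverse truncation and the edge of the wedge theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the perverse t-structure of a Stein manifold $X$ to all complexes of countably generated sheaves, by a construction which uses only their cohomology on differences of holomorphically convex sets. We prove that $R\Hom(\,\cdot\,,\OO_X)[\dim X]$ is t-exact, and faithful on the heart. This gives, in each single degree, a necessary and sufficient topological condition for the vanishing of the Dolbeault cohomology of an arbitrary open set, of local cohomology along an arbitrary locally closed set, and of the multi-microlocalizations of $\OO_X$.
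\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The generalized functions of algebraic analysis are elements of groups $\Ext^j(F,\OO_X)$, or of inductive limits of such groups, where $F$ is a sheaf of vector spaces on a complex manifold $X$ of dimension $n$. An open set gives Dolbeault cohomology, $\R^n$ gives hyperfunctions, and a system of cones gives microfunctions. In each case one must first decide for which $j$ the group vanishes.

For multi-microlocalization this was done by Honda, Prelli and Yamazaki \cite{HPY}, for certain linear configurations of submanifolds. Their fiber formula reduces the problem to local cohomology along cones, which they treat by an edge of the wedge theorem in the tradition of Martineau. Their vanishing theorem has recently been applied by Sakamoto \cite{Sa26}. Other answers are known when $F$ is attached to a smooth submanifold and a Levi form is available \cite{AG62,ES80,KS85}.

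On the other hand, there is a complete answer for $\CC$-constructible complexes. By the Riemann--Hilbert correspondence \cite{Ka84,Me84}, the cohomology sheaves of $\rh(F,\OO_X)$ correspond, degree by degree, to the perverse cohomology sheaves of $F$ \cite{BBD}. Ogus' formula for the local cohomological dimension \cite{Og73} and its analytic version \cite{RSW} are instances of this. Beyond that class it has long been known that holomorphic vanishing forces topological vanishing \cite{AF59,AN62,So63,SV66}. We show here that topology determines the holomorphic vanishing for every countably generated sheaf, in every degree. No smoothness or constructibility is assumed.

Let $X$ be Stein. The sheaves $\CC_{K_1\setminus K_2}$, where $K_2\subset K_1$ are holomorphically convex compact sets, generate a t-structure. Its truncation functors are obtained by repeatedly killing classes in the groups $H^j_{K_1\setminus K_2}(X;F)$; holomorphic coefficients play no part in this. Write $\pH^r$ for its cohomology functors. Our main result, Theorem \ref{main}, says that
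\[
\Ext^{n-r}(F,\OO_X)\simeq\Ext^n(\pH^r(F),\OO_X),
\]
and that $\Ext^n(\,\cdot\,,\OO_X)$ is exact and faithful on the heart. In particular
\[
\Ext^{n-r}(F,\OO_X)=0\iff \pH^r(F)=0,
\]
and the same equivalence holds for morphisms. The heart contains the perverse sheaves, the sheaf $\CC_{\R^n}$ on $\CC^n$, and $\CC_U[n]$ for every Stein open set $U$.

It follows that every abstract edge of the wedge theorem on $X$ is a formal consequence of the one for the sets $K_1\setminus K_2$. It also follows that the vanishing of $H^q(U;L\otimes\OO_X)$, for a local system $L$ on any open set $U$, is invariant under Galois conjugation of $L$. Finally we obtain a topological criterion for the Poincar\'e lemma in hyperfunctions for analytic systems of complex vector fields, in any degree and any corank. Treves \cite{Tr83} proposed a criterion for local solvability based on the homology of the fibers of first integrals; see \cite{CT95} for hyperfunctions in corank one.

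The difficult implication goes from topology to analysis. We introduce a large parameter $\lambda$ and let the complex Heisenberg group act on cochains with coefficients holomorphic in $m$ variables. By induction on $m$, its generators act injectively on cohomology. This makes the logarithmic size of a class a convex function on the group. Convexity then forces the orbit of a non-zero class to span far more than $\lambda^m$ dimensions at exponential precision, which finitely many holomorphic functions cannot do. The last step borrows Joseph's proof of Bernstein's inequality (see \cite{Co95}) and the counting principle of Siegel's lemma.

\medskip

Section 1 constructs the t-structure. Section 2 introduces families of cochains, and Section 3 contains the argument just described. In Section 4 we deduce an edge of the wedge theorem with arbitrary coefficients and a closed range theorem. The main theorem is proved in Section 5, and applications are given in Section 6.

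\section{Perverse truncation}

In this section we define the depth of a complex of sheaves and the associated t-structure.

\subsection{Notations}

Manifolds are countable at infinity and sheaves are sheaves of $\CC$-vector spaces. Tensor products are taken over $\CC$, and $\Ext$ denotes the global extension group of such sheaves. Otherwise we follow \cite{KS90}.

A sheaf is \emph{countable} if it is generated by countably many local sections. Every subsheaf of a constant sheaf of countable rank is countable, as one sees on a countable base of connected open sets. Hence the countable sheaves are the subquotients of these constant sheaves. They are stable under subquotients, extensions and countable sums. We denote by $\Dw(X)$ the category of bounded complexes with countable cohomology sheaves, a full triangulated subcategory of the derived category. It contains the $\R$-constructible complexes, and $\CC_Z$ for every locally closed set $Z$.

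Fix a countable base of relatively compact open sets. Let $\mathfrak B$ be the set of characteristic functions of the Boolean algebra which it generates. We call a sheaf \emph{fine} if it is a module over the sheaf of algebras of functions generated by $\mathfrak B$. The tensor product of a fine sheaf with any sheaf is fine, hence c-soft. A \emph{model} is a bounded below complex $\K$ of countable fine sheaves, with a $\CC$-linear differential. The space $\Gamma_c(\K)$ has countable dimension, being spanned by products of generators with elements of $\mathfrak B$.

\begin{lem}\label{models}
Let $X$ be a complex manifold. Every $F\in\Dw(X)$ is represented
\begin{enumerate}
\item[(i)] by a model;
\item[(ii)] by a bounded above complex of countable sums of sheaves $\CC_U$, with $U$ connected, open and Stein. This complex may be chosen to map to any given complex representing $F$.
\end{enumerate}
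\end{lem}
\begin{proof}
(i) A Godement resolution $I$ of $F$ is fine, and countably many local sections of $I$ lie in a countable fine subcomplex. Choose such a subcomplex whose cohomology sheaves surject onto those of $I$. The kernels are countable, so they vanish in a larger subcomplex of the same kind. Iterate and take the union.

(ii) Proceed by descending induction on the degree, killing at each step the top cohomology sheaf of the mapping cone by countably many local sections.
\end{proof}

\subsection{Depth}

From now on $X$ is a Stein manifold of dimension $n$, with a closed embedding $z\colon X\to\CC^m$. By a \emph{convex compact set} we mean an $\OO(X)$-convex one. An open set is \emph{Runge} if it contains the $\OO(X)$-hull of each of its compact subsets. The empty set is allowed in both cases. Finite intersections of Runge sets, interiors of convex compact sets, and sublevel sets of continuous plurisubharmonic functions on $X$ are Runge; see \cite[Chapter V]{Ho}.

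\begin{df}
A bounded complex $F$ has \emph{depth} $\ge r$ if $H^j_{K_1\setminus K_2}(X;F)=0$ for all $j<r$ and all convex compact sets $K_2\subset K_1$.
\end{df}

\begin{lem}\label{depth}
A bounded complex $F$ has depth $\ge r$ if and only if
\begin{equation}\label{open}
H^j_c(V_1\setminus V_2;F)=0\quad\text{for all $j<r$ and all Runge sets $V_2\subset V_1$.}
\end{equation}
Any complex satisfying \eqref{open}, bounded or not, has no cohomology sheaves in degrees $<r-2m$.
\end{lem}
\begin{proof}
As $K_2\subset K_1$ range over the convex compact sets with $K_i\subset V_i$, we have
\begin{equation}\label{colim}
H^j_c(V_1\setminus V_2;F)=\varinjlim H^j_{K_1\setminus K_2}(X;F).
\end{equation}
This gives one implication. Conversely, choose convex compact neighborhoods $K_2^\nu\subset K_1^\nu$ shrinking to $K_2\subset K_1$, with $K_i^{\nu+1}$ in the interior of $K_i^\nu$. For $j<r$ the transition maps between the groups $H^j_{K_1^\nu\setminus K_2^\nu}(X;F)$ factor through \eqref{open}, so they vanish. Since $\CC_{K_1\setminus K_2}=\varinjlim\CC_{K_1^\nu\setminus K_2^\nu}$, the Milnor exact sequence gives the result.

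The constant sheaf on a closed cube of $\CC^m$ has a left resolution of length $2m$ by finite sums of constant sheaves on open boxes. Hence $F$ has no cohomology in degrees $<r-2m$ on the trace of a closed cube. Now pass to the stalks.
\end{proof}

\begin{es}\label{mart}
The sheaf $\OO_X$ has depth $\ge n$. Indeed, by Serre duality $H^j_c(V_i;\OO_X)$ vanishes for $j\ne n$ and is dual to $\Omega^n(V_i)$ for $j=n$, and $\Omega^n(V_1)$ is dense in $\Omega^n(V_2)$. This is the abstract edge of the wedge theorem of Martineau and Kashiwara; see \cite{KKK}.
\end{es}

\subsection{The t-structure}

\begin{df}
A complex is \emph{cellular} if it is the homotopy colimit of a sequence $0=E_0\to E_1\to\cdots$ in which each cone is a countable sum of complexes $\CC_{K_1\setminus K_2}[i]$, with $i\ge0$ and $K_2\subset K_1$ convex compact sets. We denote by $\pD^{\le0}$ the class of cellular objects of $\Dw(X)$, and by $\pD^{\ge0}$ the class of objects of depth $\ge0$.
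\end{df}

\begin{prop}\label{tstr}
The pair $(\pD^{\le0},\pD^{\ge0})$ is a t-structure on $\Dw(X)$. Moreover $\Hom(E,G)=0$ whenever $E$ is cellular and $G$ is a bounded complex of depth $\ge1$, countable or not.
\end{prop}
\begin{proof}
By induction $\Hom(E_s,G[i])=0$ for $i\le0$, so the last assertion follows from the Milnor sequence. It remains to construct the truncation triangles. We use the small object argument, as in \cite{AJS}, and check that it stays in $\Dw(X)$.

Choose a countable family of pairs of Runge sets such that every pair is an increasing union of pairs of the family. Interiors of hulls of finite unions of closures of basic open sets will do. Put $F_0=F$ and suppose $F_s\in\Dw(X)$ defined. For each pair of the family and each $j\le0$, the space $H^j_c(V_1\setminus V_2;F_s)$ has countable dimension by Lemma \ref{models} (i). By \eqref{colim}, the elements of a basis are represented by morphisms $\CC_{K_1\setminus K_2}[-j]\to F_s$. Let $F_{s+1}$ be the cone of the sum of all these morphisms. Only finitely many $j$ occur, so $F_{s+1}\in\Dw(X)$.

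The homotopy colimit $F'$ of the $F_s$ is bounded above and has countable cohomology sheaves. Cohomology with compact supports commutes with inductive limits, so $F'$ satisfies \eqref{open} with $r=1$. By Lemma \ref{depth} it is bounded and has depth $\ge1$. The fiber of $F\to F'$ is cellular.
\end{proof}

We write ${}^p\tau$ and $\pH^r$ for the truncation and cohomology functors.

\section{Families of cochains}

In this section we introduce cochains depending on a large parameter. Here and in Sections 3 and 4, $T$ is a manifold, $\K$ is a model on $T$, and $(z,t)\colon T\to\CC^m\times\R$ is any continuous map, with $m\ge0$.

\subsection{Definition}

Put $\Co=\Gamma_c(T;\K\otimes z^{-1}\OO_{\CC^m})$. Choose non-zero homogeneous sections $e_1,e_2,\dots$ which span $\Gamma_c(T;\K)$ and which, together with $0$, form a set stable under $d$ and $\mathfrak B$. Let $Z_i(R)$ be the open $R$-neighborhood of $z(\supp e_i)$, and let $t_i$ be the maximum of $t$ on $\supp e_i$. By a partition of unity taken from $\mathfrak B$, every cochain can be written
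\begin{equation}\label{rep}
u=\sum_{i\le l}e_i\otimes f_i,\qquad f_i\in\OO(Z_i(R)),
\end{equation}
using only sections $e_i$ with supports as small as we wish. By analytic continuation,
\begin{equation}\label{cont}
u=0\iff \sum_i (e_i)_x\,f_i(\zeta)=0\ \text{ for all $x\in T$ and $|\zeta-z(x)|<R$.}
\end{equation}
Let $\|u\|_l$ be the infimum of $\max_i\sup|f_i|$ over the expressions \eqref{rep} with $R=1/l$, and let $\Co_l=\{u;\,\|u\|_l<\infty\}$. By \eqref{cont} this is a Banach space. The inclusions $\Co_l\to\Co_{l+1}$ are compact, so $\Co$ is a complex of DFS spaces \cite{Ko67}.

For $\lambda\in\N$ we define three convex balanced sets, increasing with $l$:
\begin{align*}
\sM_{l,\lambda}&=\{u;\ \|u\|_l\le e^{l\lambda}\},\\
\sN_{l,\lambda}&=\Bigl\{\sum_{i\le l}e_i\otimes f_i;\ |f_i|\le e^{-\lambda(t_i+1/l)}\text{ on }Z_i(1/l)\Bigr\},\\
\sB_{l,\lambda}&=d\sM_{l,\lambda}+\sN_{l,\lambda}.
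\end{align*}
Let $I$ be a set, with a function $\lambda\colon I\to\N$ and a filter along which $\lambda\to\infty$. ``Eventually'' refers to this filter. We identify families which eventually agree, and usually omit the index $\iota\in I$.

\begin{df}
A family $u=(u_\iota)$ in $\Co^j$ is \emph{moderate}, \emph{negligible} or \emph{null} if for some $l$ it eventually lies in $\sM_{l,\lambda}$, $\sN_{l,\lambda}$ or $\sB_{l,\lambda}$ respectively. A \emph{cocycle} is a moderate family $u$ with $du$ negligible. We denote by $\HH^j(z,t)$ the space of cocycles of degree $j$ modulo null families.
\end{df}

Let $\mathcal E$ and $\mathcal N$ be the sheaves on $\CC^m\times\R$ whose germs at $(z_0,t_0)$ are the families of holomorphic functions on a common ball about $z_0$ which eventually satisfy, respectively, $|f|\le e^{C\lambda}$ for some $C$, and $|f|\le e^{-\lambda(t_0+\ep)}$ for some $\ep>0$. We pull them back to $T$ and put $\QQ(z,t)=\mathcal E/\mathcal N$. By \eqref{rep} and \eqref{cont}, $\Gamma_c(\K\otimes\mathcal E)$ and $\Gamma_c(\K\otimes\mathcal N)$ are the spaces of moderate and of negligible families. Since the functor $\Gamma_c(\K\otimes\,\cdot\,)$ is exact,
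\begin{equation}\label{HQ}
\HH^j(z,t)=H^j_c(T;\K\otimes\QQ(z,t)).
\end{equation}

\subsection{The Heisenberg group}

Until the end of Section 3 the filter is an ultrafilter. For a moderate family $u$ we put
\[
c(u)=\inf\{s\in\R;\ e^{-s\lambda}u\text{ is null}\}\in[-\infty,\infty).
\]
Then $u$ is null if and only if $c(u)<0$. We have $c(u+u')\le\max(c(u),c(u'))$, with equality if $c(u)\neq c(u')$. For a bounded family of scalars $\theta$ we have $c(e^{\lambda\theta}u)=c(u)+\lim\re\theta$.

Put $D=\lambda^{-1}\partial_z$. For $v=(a,\xi)\in\CC^m\times\CC^m$ set
\[
P_v=a\cdot D+\xi\cdot z,\qquad W(v)f(z)=e^{\lambda P_v}f(z)=e^{\lambda(\xi\cdot z+\xi\cdot a/2)}f(z+a).
\]
With $\omega(v,v')=a\cdot\xi'-a'\cdot\xi$ we have
\begin{equation}\label{heis}
W(v)W(v')=e^{\lambda\omega(v,v')/2}\,W(v+v').
\end{equation}
A moderate family \emph{has radius} $R$ if it has an expression \eqref{rep} with $l$ fixed and $|f_i|\le e^{C\lambda}$ on $Z_i(R)$. For $|v|<R$ we then put $W(v)u=\sum e_i\otimes W(v)f_i$. By \eqref{cont} this is independent of the expression and commutes with $d$. For every $l$ there are $l'$ and $\ep>0$ such that
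\begin{equation}\label{stab}
e^{\ep\lambda}W(v)\ \text{ maps $\sM_{l,\lambda}$, $\sN_{l,\lambda}$, $\sB_{l,\lambda}$ into $\sM_{l',\lambda}$, $\sN_{l',\lambda}$, $\sB_{l',\lambda}$ for $|v|\le\ep$.}
\end{equation}
For $\ep<R$, an \emph{$\ep$-superposition} of $u$ is a family $\int W(v)u_\iota\,d\mu_\iota(v)$, where the complex measure $\mu_\iota$ is carried by $\{|v|\le\ep\}$ and eventually has mass at most $e^{\ep\lambda}$.

\begin{lem}\label{unif}
\begin{enumerate}
\item[(i)] Let $Y_\iota\subset\Co^j$ be non-empty sets such that every family $y_\iota\in Y_\iota$ is null. Then, for some $l$, we have $Y_\iota\subset\sB_{l,\lambda}$ eventually.
\item[(ii)] Let $u$ have radius $R$. The function $c(W(v)u)$ is upper semicontinuous for $|v|<R$. If the measures $\mu_\iota$ are carried by a compact subset $\Sigma$ of this ball and have mass at most $e^{s\lambda}$, then
\[
c\Bigl(\int W(v)u\,d\mu\Bigr)\le s+\sup_{v\in\Sigma}c(W(v)u).
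\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) Otherwise the largest $l=l(\iota)\le\lambda$ with $Y_\iota\not\subset\sB_{l,\lambda}$ tends to infinity. A family $y_\iota\in Y_\iota\setminus\sB_{l(\iota),\lambda}$ is not null.

(ii) Suppose $c(W(v_0)u)<\gamma$. By \eqref{heis} and \eqref{stab} there are a neighborhood of $v_0$ and an $l$ such that, eventually, $e^{-\gamma\lambda}W(v)u\in\sB_{l,\lambda}$ for all $v$ in this neighborhood. Cover $\Sigma$ by finitely many such neighborhoods. The integral differs from a suitable Riemann sum by a family with coefficients bounded by $e^{-\lambda^2}$, and we conclude by the convexity of $\sB_{l,\lambda}$.
\end{proof}

In the same way, in the situation of (i), sums of elements of $Y_\iota$ with total weight polynomial in $\lambda$ are null. So are integrals, when the coefficients $f_i$ depend continuously on the variable of integration.

\subsection{Operators of order one}

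By a \emph{generator} we mean a family of operators $L=P_w-\beta_\iota$, where $w=(a,\xi)$ is fixed, $a\ne0$, and the $\beta_\iota\in\CC$ are bounded. Choose linear coordinates $z=(z_1,z')$ with $a\cdot D=D_1$, and a quadratic form $Q^0$ with $\partial_1Q^0=-\xi\cdot z$. Put $Q_\iota=Q^0+\beta_\iota z_1$ and $Q=\lim Q_\iota$. Then $L=e^{\lambda Q_\iota}D_1e^{-\lambda Q_\iota}$.

\begin{lem}\label{seq}
There is an exact sequence
\[
\HH^{j-1}(z,t)\longrightarrow\HH^j(z',t+\re Q(z))\xrightarrow{\ e^{\lambda Q_\iota}\ }\HH^j(z,t)\xrightarrow{\ L\ }\HH^j(z,t).
\]
\end{lem}
\begin{proof}
Put $t'=t+\re Q(z)$. Multiplication by $e^{\lambda Q_\iota}$ is an isomorphism of $\QQ(z,t')$ onto $\QQ(z,t)$. Integration in $z_1$ on balls shows that $D_1$ is surjective on $\mathcal E$ and on $\mathcal N$. Its kernels are the corresponding sheaves in the variables $z'$. Hence
\[
0\to\QQ(z',t')\to\QQ(z,t)\xrightarrow{\ L\ }\QQ(z,t)\to0
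\]
is exact, and we apply \eqref{HQ}.
\end{proof}

\section{A criterion for null families}

In this section we prove the following statement, which makes no assumption on the cohomology of $\K$.

\begin{teo}\label{key}
Let $m\ge1$ and $0<\ep\le1$, and let $u$ be a moderate family of radius $4\ep$. Assume that an $\ep$-superposition $y$ of $u$ is null whenever $Ly$ is null for some generator $L$. Then $u$ is null.
\end{teo}

We keep these hypotheses throughout the section, and put $\rho=\ep/8$ and $c^*=\max(c,-\ep/2)$.

\subsection{Convexity}

\begin{lem}\label{convex}
If $y$ is a $\rho$-superposition of $u$, then $\phi_y(v)=c^*(W(v)y)$ is convex on $\{|v|<\rho\}$. It is Lipschitz on $\{|v|\le\rho/2\}$, with a constant independent of $y$.
\end{lem}
\begin{proof}
The functions $\phi_y$ are uniformly bounded, so it is enough to prove midpoint convexity. Let $|v_0\pm w|<\rho$, and let $\ell$ be a real affine function with $\ell(\pm1)>\phi_y(v_0\pm w)$. We must show that $\phi_y(v_0)\le\ell(0)$. By upper semicontinuity we may move $w=(a,\xi)$ slightly and assume $a\ne0$. Put
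\[
y_s=e^{-\lambda\ell(s)}W(v_0+sw)y,\qquad \hat y(\eta)=\int_{-1}^1e^{-i\lambda\eta s}y_s\,ds .
\]
The families $y_{\pm1}$ are null. By \eqref{heis}, $\lambda^{-1}\partial_sy_s=(P_w-\beta)y_s$ for a constant $\beta$. Hence, for any bounded real family $\eta$, the family
\[
(P_w-\beta-i\eta)\,\hat y(\eta)=\lambda^{-1}\bigl(e^{-i\lambda\eta}y_1-e^{i\lambda\eta}y_{-1}\bigr)
\]
is null. Since $\ell>-\ep/2$ on $[-1,1]$, $\hat y(\eta)$ is an $\ep$-superposition of $u$. So it is null by hypothesis.

For $b>0$ consider
\[
\kappa(s)=\frac{\sin 2b\lambda s}{\pi s}\Bigl(\frac{\sin bs}{bs}\Bigr)^{\lambda}=\frac{\lambda}{2\pi}\int\chi(\eta)e^{-i\lambda\eta s}\,d\eta .
\]
Here $\chi$ is the convolution of the characteristic function of $[-2b,2b]$ with a probability measure on $[-b,b]$. By Lemma \ref{unif} (i), the family
\[
\int_{-1}^1\kappa(s)y_s\,ds=\frac{\lambda}{2\pi}\int\chi(\eta)\hat y(\eta)\,d\eta
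\]
is null. On the other hand, for $f$ holomorphic near the closed unit disc,
\[
\Bigl|\int_{-1}^1\kappa(s)f(s)\,ds-f(0)\Bigr|\le b^{-\lambda}\sup_{|s|=1}|f|.
\]
To see this, indent the path below $0$ and split $\sin 2b\lambda s$ into two exponentials. Move the two integrals to the upper and lower unit semicircles, picking up the residue $f(0)$, and use $|\sin bs|\le e^{b|\operatorname{Im}s|}$.

The coefficients of $y_s$ are holomorphic for $|s|\le1$ and bounded there by $e^{C\lambda}$. So for $b$ large $y_0$ differs from a null family by a negligible one. Thus $y_0$ is null, as required.
\end{proof}

Suppose from now on that $u$ is not null, and put $\phi=\phi_u$. Then $\phi(0)\ge0$. We fix $\rho_1\le\rho/4$ such that
\[
\phi(x)=c(W(x)u)\ge-\ep/4\qquad(|x|\le\rho_1).
\]

\subsection{A geometrical preparation}

Let $\langle\,,\rangle$ be the real scalar product of $\CC^{2m}$. Write $\frac12\re\omega(v,w)=\langle Jv,w\rangle$, so that $J$ is skew and $|Jv|=|v|/2$. For $|v|,|w|\le\rho_1/2$ we put
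\[
g(v,w)=c(W(v)W(w)u)=\phi(v+w)+\langle Jv,w\rangle .
\]

\begin{lem}\label{peaks}
There is $b_0>0$ such that, for all small $r>0$, one can find $N\ge b_0r^{-4m}$ triples $(v_i,w_i,\alpha_i)$ with $|v_i|,|w_i|\le\rho_1/2$, $-1\le\alpha_i\le0$ and
\[
g(v_i,w_h)+\alpha_h\le g(v_i,w_i)+\alpha_i-r^2\qquad(h\ne i).
\]
\end{lem}
\begin{proof}
Let $M$ be a large constant. For $|y|\le\rho_1/4$, choose a point $x$ maximizing $\phi(x)-M|x-y|^2$ on the ball of radius $\rho_1$, and put $p=2M(x-y)$. Since $\phi$ is Lipschitz, $p$ is bounded independently of $M$. On this ball we have
\begin{equation}\label{touch}
\phi(x)+\langle p,\sigma\rangle\le\phi(x+\sigma)\le\phi(x)+\langle p,\sigma\rangle+M|\sigma|^2 .
\end{equation}
The second inequality expresses maximality, and it implies the first by convexity. Define
\[
w=(4M+J)^{-1}(p+Jx),\qquad v=x-w,\qquad\alpha=-2M|w|^2 .
\]
Then $w$, $\alpha$ and $v-y$ are $O(1/M)$, and $p+Jv=4Mw$. Let primes refer to a second point $y'$. By \eqref{touch},
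\[
g(v,w')-g(v,w)\le 4M\langle w,w'-w\rangle+M|w'-w|^2,
\]
that is,
\[
g(v,w')+\alpha'\le g(v,w)+\alpha-M|w'-w|^2 .
\]
It remains to prove that $|y'-y|\le C|w'-w|$. We can then let $y$ run over a lattice of mesh proportional to $r$.

Put $G=p'-p$ and $H=(4M+J)(w'-w)=G+J(x'-x)$. At the point $x+G/2M$, compare the upper bound \eqref{touch} attached to $x$ with the lower bound attached to $x'$. This gives
\[
\frac{|G|^2}{4M}\le\phi(x)-\phi(x')+\langle p',x'-x\rangle\le\langle G,x'-x\rangle=\langle H,x'-x\rangle .
\]
Since $|x'-x|\le2(|G|+|H|)$, it follows that $|G|$ and $|x'-x|$ are at most $C|H|$. Finally $y'-y=x'-x-G/2M$.
\end{proof}

\subsection{A Bernstein inequality}

Let $\delta>0$ be small and put $k=\lfloor\delta\lambda\rfloor$. Constants denoted by $C$ do not depend on $\delta$. Let $\PP_k$ be the Hermitian space with orthonormal basis $z^\alpha D^\beta$, $|\alpha|+|\beta|\le k$. By Leibniz' formula, eventually $|AB|\le e^{C\delta\lambda}|A||B|$ for $A,B\in\PP_{3k}$.

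\begin{lem}\label{poly}
For $|x|\le\rho_1$ and families $A,B\in\PP_{3k}$ of norm at most $1$,
\[
c(W(x)ABu)\le c^*(W(x)Bu)+C\delta .
\]
\end{lem}
\begin{proof}
We have
\[
z^\alpha D^\beta=\lambda^{-|\alpha|-|\beta|}\,\partial_\xi^\alpha\partial_a^\beta\bigl(e^{-\lambda\xi\cdot a/2}W(a,\xi)\bigr)\big|_{a=\xi=0}.
\]
Apply Cauchy's formula on the polycircle of radius $\delta$, and note that $\alpha!\beta!\le(3\delta\lambda)^{|\alpha|+|\beta|}$. This writes $A$ and $B$ as integrals of $W(v)$ over $|v|\le C\delta$ against measures of mass at most $e^{C\delta\lambda}$. In particular $Bu$ is a $\rho$-superposition of $u$. We conclude by Lemma \ref{unif} (ii) and the Lipschitz bound of Lemma \ref{convex}.
\end{proof}

Put $q=\lfloor(\dim\PP_k)^{1/2}\rfloor$. It is bounded below by a constant multiple of $(\delta\lambda)^m$.

\begin{lem}\label{bern}
There is a constant $C_1$ such that, with $\eta=C_1\delta\log(1/\delta)$ and $\delta$ small, the following holds. For each $|x|\le\rho_1$ there is a family of subspaces $E\subset\PP_{3k}$ of dimension $\ge q$ such that
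\[
c(W(x)Au)\ge\phi(x)-\eta
\]
for every family $A\in E$ of norm $1$.
\end{lem}
\begin{proof}
Put $\gamma=\phi(x)-\eta$. For $\delta$ small we have $\gamma\ge-\ep/2$. For $l$ large, the gauge of $\sB_{l,\lambda}$ evaluated at $W(x)Au$ is a seminorm $p_l(A)$ on $\PP_{3k}$, which decreases with $l$. By John's theorem there is a Hermitian seminorm $h_l$ with $h_l\le p_l\le\lambda^Ch_l$. Let $E_l$ be the sum of the eigenspaces on which $h_l(A)\ge e^{\gamma\lambda}|A|$.

Suppose that for each $l$ we have $\dim E_l\ge q$ eventually. Let $l(\iota)$ be the largest $l\le\lambda$ with this property. It tends to infinity, and $E=E_{l(\iota)}$ is as required.

Otherwise, for some $l$, the space $G=E_l^\perp$ eventually has codimension $<q$, and $c(W(x)Bu)\le\gamma$ for all bounded families $B\in G$. We derive a contradiction. Let $H$ be the orthogonal complement of $G\cap\PP_{2k}$ in $\PP_{2k}$. The requirement $AH\subset G$ imposes fewer than $q^2$ linear conditions, so it is met by some $A=\sum a_{\alpha\beta}z^\alpha D^\beta\in\PP_k$ of norm $1$.

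Let $B\in\PP_{2k}$ be a bounded family. Apply Lemma \ref{poly} to its component in $G$, and the inclusion $AH\subset G$ to its component in $H$. We get $c(W(x)ABu)\le\gamma+C\delta$. A second application of Lemma \ref{poly}, with $e^{-C\delta\lambda}AB$ in place of $B$, gives
\begin{equation}\label{ideal}
c(W(x)B'ABu)\le\gamma+C\delta\quad\text{for all bounded families }B,B'\in\PP_{2k}.
\end{equation}

The operator $A^{(\alpha,\beta)}=(\lambda\operatorname{ad}D)^\alpha(-\lambda\operatorname{ad}z)^\beta A$ is obtained by differentiating the symbol of $A$. So Taylor's formula reads
\[
a_{\alpha\beta}=\frac1{\alpha!\beta!}\sum_{\mu,\nu}\frac{(-z)^\mu}{\mu!}\,A^{(\alpha+\mu,\beta+\nu)}\,\frac{(-D)^\nu}{\nu!}.
\]
Only terms with $s=|\alpha+\beta+\mu+\nu|\le k$ occur, and for these
\[
\frac{(2\lambda)^s}{\alpha!\beta!\mu!\nu!}\le\frac{(8m\lambda)^s}{s!}\le\Bigl(\frac{8em\lambda}{k}\Bigr)^k .
\]
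Choose $\alpha,\beta$ with $|a_{\alpha\beta}|\ge\lambda^{-C}$ and expand the commutators. We obtain $1=\sum\theta_iB_i'AB_i$ with polynomially many terms, where $B_i,B'_i\in\PP_{2k}$ have norm $1$ and $|\theta_i|\le e^{C\lambda\delta\log(1/\delta)}$. By \eqref{ideal} and Lemma \ref{unif} (i),
\[
\phi(x)\le\gamma+C\delta\log(1/\delta),
\]
where $C$ does not depend on $C_1$. This is absurd if $C_1>C$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

Increase $C_1$ so that the error term of Lemma \ref{poly} is at most $\eta$. Apply Lemma \ref{peaks} with $r^2=3\eta$, and let $E^{(i)}$ be the space given by Lemma \ref{bern} at the point $v_i+w_i$. Then
\begin{equation}\label{many}
\dim\bigoplus_{i=1}^NE^{(i)}\ge C^{-1}\eta^{-2m}(\delta\lambda)^m\ge \frac{\lambda^m}{C'\,\delta^{m}\log^{2m}(1/\delta)} .
\end{equation}
For $A_i\in E^{(i)}$ put $u_i=e^{\lambda\alpha_i}W(w_i)A_iu$, and write $\sum_iu_i=\sum_\nu e_\nu\otimes g_\nu$. The functions $g_\nu$ are finite in number and depend linearly on $(A_i)$. If all $|A_i|\le1$, they are eventually bounded by $e^{C\lambda}$ on $Z_\nu(3\ep)$.

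Cover $Z_\nu(2\ep)$ by finitely many balls of radius $\ep/2$ centered in it. Require $g_\nu$ to vanish to order $b\lambda$ at the centers. By Schwarz' lemma we then have $|g_\nu|\le e^{C\lambda}2^{-b\lambda}$ on $Z_\nu(2\ep)$. For a suitable integer $b$, independent of $\delta$, this implies
\begin{equation}\label{small}
c\Bigl(W(v)\sum_iu_i\Bigr)\le-4\qquad(|v|\le\ep).
\end{equation}
We have imposed at most $C\lambda^m$ linear conditions. Fix $\delta$ so small that this is less than \eqref{many}. Then there is a solution with $\max_i|A_i|=1$. Since $N$ does not depend on $\iota$, there is one index $i$ with $|A_i|=1$ eventually. Lemmas \ref{bern}, \ref{poly} and \ref{peaks} give
\begin{align*}
c(W(v_i)u_i)&\ge g(v_i,w_i)+\alpha_i-\eta\ge-3,\\
c(W(v_i)u_h)&\le g(v_i,w_h)+\alpha_h+\eta\le g(v_i,w_i)+\alpha_i-2\eta\qquad(h\ne i).
\end{align*}
Thus $c(W(v_i)\sum_hu_h)\ge-3$, which contradicts \eqref{small}. \hfill$\square$

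\section{The edge of the wedge theorem with coefficients}

In this section we draw the analytic consequences of the topological condition
\begin{equation}\tag{$\mathrm T_j$}
H^j_c(\{t+\re Q(z)\ge0\};\K)=0\quad\text{for all polynomials $Q$ of degree $\le2$.}
\end{equation}

\subsection{Vanishing}

\begin{teo}\label{van}
Assume $(\mathrm T_j)$. Then $\HH^j(z,t)=0$ for every filter. More precisely, for each $l$ there is $l'$ such that, for all large $\lambda$, every $u\in\sM_{l,\lambda}$ of degree $j$ with $du\in\sN_{l,\lambda}$ belongs to $\sB_{l',\lambda}$.
\end{teo}
\begin{proof}
If the second assertion failed, we could choose a counterexample with $\lambda\ge l'$ for each $l'$. This would give a non-null cocycle for any free ultrafilter on $\N$. So it suffices to prove that $\HH^j(z,t)=0$ for ultrafilters. We argue by induction on $m$.

Let $m=0$. Then $\mathcal E$ is a constant sheaf. A scalar family $f$ lies in $\mathcal N$ exactly where $t+\nu(f)<0$, with $\nu(f)=\lim\lambda^{-1}\log|f|$. A finite dimensional space of scalar families has a basis adapted to the filtration by $\nu$. Hence $\QQ(z,t)$ is a filtrant union of finite sums of sheaves $\CC_{\{t+s\ge0\}}$, $s\in\R$. We conclude by \eqref{HQ} and $(\mathrm T_j)$.

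Let $m\ge1$. Condition $(\mathrm T_j)$ passes from $(z,t)$ to $(z',t+\re Q(z))$. By induction and Lemma \ref{seq}, every generator is injective on $\HH^j(z,t)$. If $u$ is a cocycle and $\ep$ is small, then all $\ep$-superpositions of $u$ are cocycles by \eqref{stab}. So $u$ is null by Theorem \ref{key}.
\end{proof}

\begin{cor}\label{edge}
Assume $(\mathrm T_{j-1})$ and $(\mathrm T_j)$. Then
\[
H^j_c(\{t\ge0\};\K\otimes z^{-1}\OO_{\CC^m})=0 .
\]
\end{cor}
\begin{proof}
Take $I=\N$ with the cofinite filter, and put $(\Delta f)_\lambda=f_{\lambda+1}-f_\lambda$. By taking partial sums we see that $\Delta$ is surjective on $\mathcal E$, and on $\mathcal N$ where $t<0$. In both cases its kernel consists of the constant sequences. Where $t\ge0$ the sequences in $\mathcal N$ decrease exponentially, and $\Delta$ is bijective on $\mathcal N$. We obtain an exact sequence
\[
0\to(z^{-1}\OO_{\CC^m})_{\{t\ge0\}}\to\QQ(z,t)\xrightarrow{\ \Delta\ }\QQ(z,t)\to0 .
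\]
Now apply Theorem \ref{van} in degrees $j-1$ and $j$.
\end{proof}

\subsection{Closed range}

Passing to the dual complex requires one more piece of information.

\begin{teo}\label{closed}
Assume that $z$ is bounded, $t=0$ and $(\mathrm T_j)$ holds. Then $d\Co^j\cap\Co_l$ is closed in $\Co_l$ for every $l$.
\end{teo}

We need a lemma on double sequences. Let $\mathcal V$ and $\UU_1,\UU_2,\dots$ be free ultrafilters on $\N$. On the set of pairs $(i,\lambda)$ consider the ultrafilter $\UU$ defined by $\lim_\UU=\lim_{i,\mathcal V}\lim_{\lambda,\UU_i}$. The $i$-th row $u^i$ of a family $u$ is a family for $\UU_i$. We call a moderate family $u$ \emph{null by rows} if there is $\ep>0$ such that, for $\mathcal V$-almost all $i$, the families $e^{\ep\lambda}W(v)u^i$, $|v|\le\ep$, are null for $\UU_i$. Such families form a vector space, which contains the null families by \eqref{stab}.

\begin{lem}\label{rows}
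Assume that $z$ is bounded and $(\mathrm T_{j-1})$ holds, with $t$ arbitrary. Then a cocycle $u$ of degree $j$ which is null by rows is null.
\end{lem}
\begin{proof}
We again use induction on $m$. Let $m=0$. Then $u$ takes values in a finite dimensional subspace of $\Gamma_c(T;\K^j)$. Choose a basis $(b_\alpha)$ of this subspace adapted to the filtration
\[
\Gamma_s=d\Gamma_c(T;\K^{j-1})+\Gamma_c(\{t<s\};\K^j).
\]
Put $s_\alpha=\inf\{s;\,b_\alpha\in\Gamma_s\}$, and write $u=\sum f_\alpha b_\alpha$. For any ultrafilter,
\[
c(u)=\max_\alpha\bigl(s_\alpha+\lim\lambda^{-1}\log|f_\alpha|\bigr).
\]
The inequality $\le$ follows from the definitions. For the other, take $s<s_\alpha$ and apply a linear form which is $1$ on $b_\alpha$ and vanishes on $\Gamma_s$ and on the other basis vectors. On a null family this form is $O(e^{-s\lambda})$. The formula shows that $c(u)=\lim_{\mathcal V}c(u^i)<0$.

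Let $m\ge1$. For $\ep$ small, every $\ep$-superposition $y$ of $u$ is a cocycle. It is also null by rows, by Lemma \ref{unif} (ii) applied in each row. By Theorem \ref{key} it suffices to show that $y$ is null when $Ly$ is null for a generator $L$.

By Lemma \ref{seq}, $y$ differs by a null family from $e^{\lambda Q_\iota}y'$, where $y'$ is a cocycle for $(z',t+\re Q(z))$. Thus $e^{\lambda Q_\iota}y'$ is null by rows. For $v'\in\CC^{2(m-1)}$ we have
\[
e^{\lambda Q_\iota}W(v')=e^{\lambda\theta}W(v)e^{\lambda Q_\iota},
\]
where $v$ and $\theta$ are independent of $\iota$ and tend to $0$ with $v'$. Hence there is $\ep'>0$ such that, for almost all $i$, the $i$-th row of $e^{\lambda Q_\iota}e^{2\ep'\lambda}W(v')y'$ is null for all $|v'|\le\ep'$.

Let $Q^i$ be the limit of $Q_\iota$ in the $i$-th row. For $\UU_i$ we have $\HH^{j-1}(z,t)=0$ by Theorem \ref{van}. So Lemma \ref{seq} shows that $e^{2\ep'\lambda}W(v')y'^{\,i}$ is null for $(z',t+\re Q^i(z))$. Since $z$ is bounded, $|Q^i(z)-Q(z)|<\ep'$ on $T$ for almost all $i$. Therefore $y'$ is null by rows for $(z',t+\re Q(z))$. By induction $y'$ is null, and so is $y$.
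\end{proof}

\noindent\textbf{Proof of Theorem \ref{closed}.}
Let $S$ be the set of $g\in d\Co^j$ with $\|g\|_l<1$. We first show that there is $l_1$ such that, for each $g\in S$,
\begin{equation}\label{approx}
e^{2\lambda}g\in\sB_{l_1,\lambda}\quad\text{for all large }\lambda .
\end{equation}
Otherwise, for each $i$ there are $g_i=dh_i\in S$ and a free ultrafilter $\UU_i$ along which $e^{2\lambda}g_i\notin\sB_{i,\lambda}$. The family $e^{2\lambda}g_i$ is then a cocycle for $\UU$ which is not null. But for $v=(a,\xi)$ with $|v|\le1/4l$ we have
\[
W(v)g_i=e^{\lambda(\xi\cdot z+\xi\cdot a/2)}\sum_{p\ge0}\frac{(a\cdot\partial)^pg_i}{p!},\qquad
\Bigl\|\frac{(a\cdot\partial)^pg_i}{p!}\Bigr\|_{2l}\le2^{-p}.
\]
Fix $i$ and a large constant $b$. The terms with $p\ge b\lambda$ give a family which remains negligible after multiplication by $e^{3\lambda}$. The other terms give the differential of the same expression in $h_i$, which is moderate by Cauchy's inequalities. So $e^{2\lambda}g_i$ is null by rows. This contradicts Lemma \ref{rows} in degree $j+1$.

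Now let $g\in S$. By \eqref{approx}, for large $\lambda$ we can write $g=dh_\lambda+n_\lambda$, with $\|h_\lambda\|_{l_1}\le e^{l_1\lambda}$ and $\|n_\lambda\|_{l_1}\le e^{-2\lambda}$. Apply Theorem \ref{van} to $e^\lambda(h_{\lambda+1}-h_\lambda)$. We find $l_2\ge l_1$, independent of $g$, and cochains $n'_\lambda$ such that, for $\lambda\ge\lambda_0$,
\[
n_\lambda-n_{\lambda+1}=e^{-\lambda}dn'_\lambda,\qquad\|n'_\lambda\|_{l_2}\le1 .
\]
Thus $g=d\bigl(h_{\lambda_0}+\sum_{\lambda\ge\lambda_0}e^{-\lambda}n'_\lambda\bigr)\in d\Co^j_{l_2}$.

Consider the Banach spaces $Y_s=\{h\in\Co^j_s;\ dh\in\Co_l\}$, with the graph norm. We have shown that $Y_{l_2}$ and $Y_{l_2+1}$ have the same image $d\Co^j\cap\Co_l$. By the open mapping theorem,
\[
\operatorname{dist}_{Y_{l_2}}(h,\ker d)\le C\bigl(\|dh\|_l+\|h\|_{l_2+1}\bigr)\qquad(h\in Y_{l_2}).
\]
The inclusion $Y_{l_2}\to\Co_{l_2+1}$ is compact, so this estimate implies that $d\colon Y_{l_2}\to\Co_l$ has closed range. \hfill$\square$

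\section{Exactness}

In this section we return to the Stein manifold $X$ and prove the main theorem. We use freely that a holomorphic vector bundle on a Stein manifold is a direct summand of a trivial one. In particular $\Ext^j(F,\OO_X)$ and $\Ext^j(F,\Omega^n_X)$ vanish together.

\subsection{Duality}

Let $\K$ be a model of $F\in\Dw(X)$. Let $G$ be one of the sheaves $z^{-1}\OO_{\CC^m}$, $\OO_X$, or the sheaf $\mathcal A^{0,p}$ of real analytic $(0,p)$-forms. We give $\Gamma_c(\K\otimes G)$ the inductive topology for the maps
\[
G(\supp e)\ni f\mapsto e\otimes f,\qquad e\in\Gamma_c(\K).
\]
For $G=z^{-1}\OO_{\CC^m}$ this is the DFS topology of $\Co$. A neighborhood of $X$ in $\CC^m$ retracts holomorphically onto $X$ \cite{DG60}. Hence $\Co_X=\Gamma_c(\K\otimes\OO_X)$ is a topological direct summand of the complex $\Co$. The same argument for the embedding $(z,\bar z)$ shows that each $\Gamma_c(\K^i\otimes\mathcal A^{0,p})$ is a DFS space.

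\begin{lem}\label{dual}
If $H^j(\Co_X)=0$ and $d\Co_X^j$ is closed, then $\Ext^{n-j}(F,\OO_X)=0$.
\end{lem}
\begin{proof}
Let $\mathcal B^{n,\bullet}$ be the Dolbeault complex with hyperfunction coefficients. It is a flabby, hence injective, resolution of $\Omega^n_X$. For a compact set $S$, the dual of $\mathcal A^{0,p}(S)$ is $\Gamma_S(\mathcal B^{n,n-p})$. So a continuous linear form on $\Gamma_c(\K^i\otimes\mathcal A^{0,p})$ is a linear map $\Gamma_c(\K^i)\to\Gamma_c(\mathcal B^{n,n-p})$ which does not increase supports. As $\K^i$ is c-soft, this is the same thing as a morphism $\K^i\to\mathcal B^{n,n-p}$. Therefore the dual of $\Gamma_c(\K\otimes\mathcal A^{0,\bullet})$ computes $R\Hom(F,\Omega^n_X)[n]$.

The map $\Co_X\to\Gamma_c(\K\otimes\mathcal A^{0,\bullet})$ is a continuous quasi-isomorphism. By the open mapping and Hahn--Banach theorems, the dual of a DFS complex is exact at each place where the complex is exact and the outgoing differential has closed range. Apply this first to the mapping cone, then to $\Co_X$.
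\end{proof}

\begin{prop}\label{half}
An object $F\in\Dw(X)$ has depth $\ge r$ if and only if $\Ext^j(F,\OO_X)=0$ for all $j>n-r$.
\end{prop}
\begin{proof}
Suppose that $F$ has depth $\ge r$. By Lemma \ref{depth}, $(\mathrm T_j)$ holds for $j<r$ whenever $T$ is a Runge set and $t$ is a continuous plurisubharmonic function on $X$.

Corollary \ref{edge} with $T=X$ and $t=0$ shows that $\Co$ is exact in degrees $<r$. With $t=|z|^2-R^2$ it shows that a cochain of degree $r$ supported in $X_R=\{|z|<R\}$, if it is exact on $X$, is already exact on $X_R$. Each $\Co_l$ consists of cochains supported in some $X_R$. So Theorem \ref{closed}, applied on $X_R$, shows that $d\Co^{r-1}\cap\Co_l$ is closed in $\Co_l$. Since $\Co^r$ is a DFS space, $d\Co^{r-1}$ is closed. These properties pass to the summand $\Co_X$, and Lemma \ref{dual} gives the vanishing.

Conversely, assume the vanishing and put $q=n-r$. Represent $F$ by a complex with terms $\bigoplus\CC_{U_\alpha}$, as in Lemma \ref{models} (ii). Then $R\Hom(F,\Omega^n_X)$ is computed by a complex $E$ of nuclear Fr\'echet spaces $\prod\Omega^n(U_\alpha)$, which is exact in degrees $>q$.

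Let $V_2\subset V_1$ be Runge sets. The complexes $E\mathbin{\widehat\otimes}\Omega^n(V_i)$ are exact in degrees $>q$. Their $q$-cocycles are $Z^q(E)\mathbin{\widehat\otimes}\Omega^n(V_i)$, so restriction from $V_1$ to $V_2$ has dense range on $q$-cocycles. Hence the dual complexes are exact in degrees $<-q$, and the transposed map is injective on $H^{-q}$. By Serre duality on the sets $U_\alpha\times V_i$, these duals compute
\[
R\Gamma_c(X\times V_i;\,p_1^{-1}F\otimes\OO_{X\times X})[2n],
\]
where $p_1$ is the first projection. It follows that
\[
H^j_c(X\times(V_1\setminus V_2);\,p_1^{-1}F\otimes\OO_{X\times X})=0\qquad(j<n+r).
\]
On the Stein manifold $X\times X$ the structure sheaf of the diagonal has a left resolution of length $n$ by vector bundles. Thus $H^j_c(V_1\setminus V_2;F\otimes\OO_X)=0$ for $j<r$. The same holds with $\Omega^p_X$ in place of $\OO_X$, and $F\simeq F\otimes\Omega^\bullet_X$ gives \eqref{open}.
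\end{proof}

\subsection{The main theorem}

\begin{teo}\label{main}
Let $X$ be a Stein manifold of dimension $n$, let $F\in\Dw(X)$ and let $r\in\mathbb Z$.
\begin{enumerate}
\item[(i)] $F\in\pD^{\ge r}$ if and only if $\Ext^j(F,\OO_X)=0$ for all $j>n-r$.
\item[(ii)] $F\in\pD^{\le r}$ if and only if $\Ext^j(F,\OO_X)=0$ for all $j<n-r$.
\item[(iii)] There is a natural isomorphism $\Ext^{n-r}(F,\OO_X)\simeq\Ext^n(\pH^r(F),\OO_X)$.
\item[(iv)] The functor $\Ext^n(\,\cdot\,,\OO_X)$ is exact and faithful on the heart.
\end{enumerate}
In particular $\Ext^{n-r}(F,\OO_X)=0$ if and only if $\pH^r(F)=0$. A morphism $f$ induces on $\Ext^{n-r}(\,\cdot\,,\OO_X)$ a map which is zero, injective or surjective if and only if $\pH^r(f)$ is zero, an epimorphism or a monomorphism respectively.
\end{teo}
\begin{proof}
Assertion (i) is Proposition \ref{half}. The direct implication in (ii) follows from Proposition \ref{tstr} and Example \ref{mart}. So the contravariant functor $R\Hom(\,\cdot\,,\OO_X)[n]$ is t-exact. This gives (iii) and the exactness in (iv).

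If $\Ext^j(G,\OO_X)=0$ for all $j$, then $G$ has arbitrarily large depth by (i), so $G=0$ by Lemma \ref{depth}. Applied to $G={}^p\tau^{>r}F$, this proves the converse in (ii). Applied to objects of the heart, it shows that the exact functor in (iv) kills no non-zero object. Hence this functor is faithful, and the last assertions follow.
\end{proof}

\begin{es}
The heart consists of the objects $F$ with $\Ext^j(F,\OO_X)=0$ for $j\ne n$.
\begin{enumerate}
\item It contains $\CC_U[n]$ for a Stein open set $U$, $\CC_K$ for a convex compact set $K$, and $\CC_{\R^n}$ when $X=\CC^n$. The corresponding spaces are those of holomorphic functions, analytic functionals and hyperfunctions.
\item It contains the perverse sheaves. Indeed, for these the groups with $j<n$ vanish by the Riemann--Hilbert correspondence. Condition \eqref{open} with $r=0$ follows from stratified Morse theory, because a strictly plurisuperharmonic Morse function has index at least $\dim_\CC S$ on a complex stratum $S$. So our t-structure induces the middle perverse one on $\CC$-constructible complexes.
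\end{enumerate}
\end{es}

\begin{oss}
The truncation takes countably many steps, and we do not claim that it preserves $\R$-constructibility. This is why Proposition \ref{half} is needed for arbitrary countable sheaves, even to study one degree for a subanalytic open set. We obtain no statement for tempered or Whitney holomorphic functions.
\end{oss}

\section{Applications}

In this section we apply Theorem \ref{main} first to global, then to local questions.

\subsection{Dolbeault cohomology and local cohomology}

Since $H^q(U;\OO_X)=\Ext^q(\CC_U,\OO_X)$ and $H^q_Z(X;\OO_X)=\Ext^q(\CC_Z,\OO_X)$, the next two results are special cases of the theorem.

\begin{cor}
Let $U$ be any open subset of $X$ and let $q\ge0$.
\begin{enumerate}
\item[(i)] $H^q(U;\OO_X)=0$ if and only if $\pH^{n-q}(\CC_U)=0$.
\item[(ii)] Put $\widehat U_q={}^p\tau^{\ge n-q}\CC_U$. Then $\Ext^j(\widehat U_q,\OO_X)$ is isomorphic to $H^j(U;\OO_X)$ for $j\le q$, and vanishes for $j>q$.
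\end{enumerate}
\end{cor}

Thus the complex $\widehat U_q$ plays, for cohomology classes of degree at most $q$, the part which the envelope of holomorphy plays for functions.

\begin{cor}
Let $Z$ be any locally closed subset of $X$. Then $H^q_Z(X;\OO_X)=0$ if and only if $\pH^{n-q}(\CC_Z)=0$. The edge of the wedge property
\[
H^j_Z(X;\OO_X)=0\qquad(j<q)
\]
holds if and only if $\CC_Z[n-q]$ is cellular.
\end{cor}

For a field automorphism $\sigma$ of $\CC$, continuous or not, let $F^\sigma$ be the complex obtained from $F$ by extension of scalars along $\sigma$.

\begin{cor}
For $F\in\Dw(X)$ and any $q$, the groups $\Ext^q(F,\OO_X)$ and $\Ext^q(F^\sigma,\OO_X)$ vanish together. In particular, for a local system $L$ of finite rank on an open subset $U$ of $X$,
\[
H^q(U;L\otimes\OO_X)=0\iff H^q(U;L^\sigma\otimes\OO_X)=0 .
\]
\end{cor}
\begin{proof}
The equivalence $F\mapsto F^\sigma$ preserves depth, so it commutes with $\pH^{n-q}$. For the second assertion, take for $F$ the extension by zero of the dual of $L$.
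\end{proof}

\subsection{Multi-microlocalization and $\mathcal D$-modules}

Recall that a projective sequence $(P_\nu)$ is \emph{essentially zero} if for each $\nu$ some transition morphism $P_{\nu'}\to P_\nu$ vanishes.

\begin{prop}\label{germ}
Let $\cdots\to F_2\to F_1$ be a sequence in $\Dw(X)$. Then $\varinjlim\Ext^{n-r}(F_\nu,\OO_X)=0$ if and only if $(\pH^r(F_\nu))$ is essentially zero.
\end{prop}
\begin{proof}
The condition is sufficient by Theorem \ref{main}. Conversely, by Lemma \ref{models} (ii) the inductive system is represented by continuous morphisms of complexes $E_\nu$ of Fr\'echet spaces. Fix $\nu$ and put $j=n-r$. If the limit vanishes, then $Z^j(E_\nu)$ is the union of the images of the Fr\'echet spaces
\[
\{(f,h)\in Z^j(E_\nu)\times E^{j-1}_{\nu'};\ f=dh\text{ in }E_{\nu'}\},\qquad\nu'\ge\nu .
\]
By the theorems of Baire and Banach, one of these images is the whole space. So one transition map vanishes on $\Ext^j(F_\nu,\OO_X)$, and Theorem \ref{main} applies.
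\end{proof}

Let $\chi$ be a family of real analytic submanifolds of $X$ satisfying the conditions H1, H2 and H3 of \cite{HPY}, and let $p\in S^*_\chi$. We assume no compatibility of $\chi$ with the complex structure. The fiber formula \cite[\S2.2]{HPY} provides, in local coordinates, an increasing sequence of closed cones $G_\nu$ and a decreasing sequence of neighborhoods $U_\nu$ of the base point such that
\[
H^k(\mu_\chi(\,\cdot\,))_p=\varinjlim H^k_{G_\nu}(U_\nu;\,\cdot\,).
\]
Proposition \ref{germ} now gives the following.

\begin{teo}
Let $F\in\Dw(X)$ and $k\in\mathbb Z$. Then
\[
H^k\bigl(\mu_\chi\rh(F,\OO_X)\bigr)_p=0
\]
if and only if the sequence $\pH^{n-k}(F_{G_\nu\cap U_\nu})$ is essentially zero.
\end{teo}

Finally, let $M$ be an open subset of $\R^{n+d}$. Let $f\colon M\to\CC^n$ be a real analytic map with $df_1\wedge\dots\wedge df_n$ nowhere zero. Let $\mathcal M$ be the $\mathcal D$-module defined by the complex vector fields which annihilate $f_1,\dots,f_n$. Every real analytic involutive system of $d$ independent complex vector fields is locally of this form.

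\begin{teo}
Let $x\in M$ and $q\ge0$. Then $\mathcal E\mathit{xt}^q_{\mathcal D}(\mathcal M,\mathcal B_M)_x=0$ if and only if every open neighborhood $U$ of $x$ contains another one, $U'$, such that the morphism
\[
\pH^{d-q}(Rf_!\CC_{U'})\longrightarrow\pH^{d-q}(Rf_!\CC_U)
\]
is zero.
\end{teo}
\begin{proof}
The complexification $f_\CC$ of $f$ is a submersion with fibers of complex dimension $d$. By the relative Poincar\'e lemma, the complex of holomorphic solutions of $\mathcal M$ is $f_\CC^{-1}\OO_{\CC^n}\simeq f_\CC^{\,!}\OO_{\CC^n}[-2d]$. Applying $R\Gamma_M[n+d]$ gives $\rh_{\mathcal D}(\mathcal M,\mathcal B_M)\simeq f^!\OO_{\CC^n}[n-d]$. By Verdier duality, the stalk in question is
\[
\varinjlim_{U\ni x}\Ext^{n-(d-q)}(Rf_!\CC_U,\OO_{\CC^n}).
\]
If $\K$ is a model of $\CC_U$, the sheaves $f_!\K^i$ are c-soft and their spaces of compactly supported sections have countable dimension. Hence $Rf_!\CC_U\in\Dw(\CC^n)$, and we conclude by Proposition \ref{germ}.
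\end{proof}

\end{document}
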